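\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Id}{Id}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\bx}{\mathbf{x}}

\title{Uniqueness of the Ricci flow coming out of rough metric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Ricci flow with curvature bounded by $\alpha/t$ is determined by its initial metric space, provided its second intermediate Ricci curvature is bounded from below. This covers PIC1 lower bounds in all dimensions and Ricci lower bounds in dimension three. No regularity, compactness or noncollapsing is assumed. As a consequence, an arbitrary metric cone is smoothed out by at most one such flow, and this flow is a gradient expander.
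\end{abstract}
\maketitle

\section{Introduction}

Let $C(X)$ be the Euclidean cone over a compact metric space $X$. We ask in how many ways the Ricci flow can turn $C(X)$ into a smooth manifold. The model solutions come from expanding gradient Ricci solitons, or \emph{expanders}. These are complete manifolds $(M^n,g)$ carrying a function $f$ such that
\begin{equation}\label{egs}
\Ric(g)+\frac g2=\nabla^2f.
\end{equation}
If $\varphi_t$ is the flow of $-\nabla f/t$ with $\varphi_1=\Id$, then $t\varphi_t^*g$ is a Ricci flow.

Deruelle \cite[Theorem 1.3]{Der16} proved that if $X$ is a smooth simply connected Riemannian manifold with $\Rm\ge1$, then exactly one expander with nonnegative curvature operator is asymptotic to $C(X)$. Flower, Lee and Schulze \cite{FLS26} have recently extended the uniqueness to arbitrary links and to flows with nonnegative sectional curvature. The existence theory for rough initial data works under weaker curvature conditions \cite{ST21,Lai19}, and our aim is to prove uniqueness there. We need two definitions.

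\begin{defn}
A Riemannian manifold of dimension $n\ge3$ satisfies $\Ric_2\ge-\kappa$ if
$$\sec(e_0,e_1)+\sec(e_0,e_2)\ge-\kappa$$
for every orthonormal triple $(e_0,e_1,e_2)$.
\end{defn}

If $n=3$, this means $\Ric\ge-\kappa$. In every dimension, $\Ric_2\ge0$ follows from each of the following conditions: nonnegative sectional curvature, $2$-nonnegative curvature operator, weakly PIC1.

\begin{defn}
A complete connected Ricci flow $(M^n,g(t))_{t\in(0,T]}$ is \emph{controlled} if there are constants $\alpha,\kappa\ge0$ such that
$$|\Rm(g(t))|\le\frac{\alpha}{t},\qquad \Ric_2(g(t))\ge-\kappa,\qquad t\in(0,T].$$
The distances $d_{g(t)}$ then converge as $t\to0$ to a distance $d_0$ inducing the topology of $M$ \cite[Lemma 3.1]{ST21}. We call $(M,d_0)$ the \emph{initial condition} of the flow.
\end{defn}

The initial condition is also the pointed Gromov--Hausdorff limit of $(M,d_{g(t)},p)$, as in \cite{Der16}. By a \emph{PIC1 limit space} we mean a pointed Gromov--Hausdorff limit of complete $n$-manifolds on which $\Rm+\Id$ is weakly PIC1 and all unit balls have volume at least some fixed positive number. For $n=3$ these are, up to scaling, the uniformly noncollapsed Ricci limit spaces. Our first result is the following.

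\begin{theo}\label{theo-I}
Let $n\ge3$ and let $X$ be a compact metric space.
\begin{enumerate}
\item Up to isometry, at most one controlled Ricci flow on $(0,T]$ has initial condition $C(X)$. If it exists, it is the flow of an expander with $\Ric_2\ge0$.
\item Two expanders with $\Ric_2\ge0$ and isometric asymptotic cones are isometric.
\item If $C(X)$ is a PIC1 limit space, then exactly one expander with $\Ric_2\ge0$ is asymptotic to $C(X)$. This expander is weakly PIC1.
\end{enumerate}
\end{theo}

The cones of \cite{Der16} are PIC1 limit spaces, since they are blow-downs of the expanders built there. The new part of (3) is the uniqueness: the existence rests on \cite{ST21,Lai19}, see also \cite{SS13,CLP24}. In dimension three we obtain a classification.

\begin{coro}\label{coro-3d}
Taking the link of the asymptotic cone gives a bijection between isometry classes of three-dimensional expanders with $\Ric\ge0$ and isometry classes of Alexandrov two-spheres of curvature at least $1$. Every such expander has nonnegative sectional curvature.
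\end{coro}

Theorem \ref{theo-I} follows from our second result, in which the initial condition is arbitrary.

\begin{theo}\label{theo-II}
Let $(M^n,g(t))_{t\in(0,T]}$ and $(N^n,h(t))_{t\in(0,T]}$, $n\ge3$, be controlled Ricci flows, and let $\phi:M\to N$ be an isometry between their initial conditions. Then $\phi$ is a smooth diffeomorphism and $\phi^*h(t)=g(t)$ for all $t\in(0,T]$.
\end{theo}

The case of surfaces with curvature bounded from below follows by taking the product with a line.

Simon and Topping \cite{ST21} for $n=3$, and Lai \cite{Lai19} for $n\ge4$, proved that every PIC1 limit space is the initial condition of a complete Ricci flow with $|\Rm|\le C/t$ and $\Rm+C\Id$ weakly PIC1. Such a flow is controlled, so Theorem \ref{theo-II} has the following immediate consequence.

\begin{coro}
Every PIC1 limit space is the initial condition of a controlled Ricci flow, and any two such flows agree as long as both are defined. In particular, the space has a canonical smooth structure, for which all its isometries are smooth.
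\end{coro}

Let us compare this with earlier work. Deruelle, Schulze and Simon \cite[Problem 1.1]{DSS22} asked how to compare two flows with the same initial metric space under the bounds $\Ric\ge-1$ and $|\Rm|\le\alpha/t$. They proved exponential closeness for Reifenberg initial data with suitable bi-Lipschitz charts. Flower \cite{Flo26} proved uniqueness for noncollapsed Reifenberg initial data under a sectional curvature lower bound.

The closest work is \cite{FLS26}. Its first theorem is Theorem \ref{theo-II} for flows with $\sec\ge0$. Its second theorem allows a negative PIC2 lower bound, for compact initial data that are smooth outside a closed null set and weakly PIC2 near that set. Theorem \ref{theo-II} contains both. Chan, Lavoyer and Lee \cite{CLL26} proved that noncollapsed flows with a PIC1 lower bound are stable under small $L^\infty$ perturbations. They also obtained existence and uniqueness of expanders for smooth spherical links on which $\Rm-\Id$ is weakly PIC2.

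Some curvature assumption is needed, since uniqueness fails for general cones \cite{AK22,DOS26}. For $n=3$, Theorem \ref{theo-II} settles the problem of \cite{DSS22} for complete flows with no further hypothesis. For $n\ge4$ we do not know whether $\Ric_2$ can be replaced by $\Ric$.

From \cite{FLS26} we take the following scheme: shift one flow in time, smooth $\phi$ by the heat semigroup, evolve the resulting map, and compare volumes. There the map evolves by the harmonic map heat flow, which preserves $1$-Lipschitz maps when the target has $\sec\ge0$ (see also \cite{BB15,LT22}). We use a different evolution. The paper is organized along the following steps.

\begin{enumerate}
\item In Section \ref{sec-mcf} we move the \emph{graph} of the map by mean curvature in $M\times N$, following Tsui and Wang \cite{TW04}. The ambient metric evolves by the Ricci flow at half speed, a coupling introduced by Lee, Tam and Wan \cite{LTW23}. The maps that do not increase \emph{areas} are then preserved when $\Ric_2\ge0$. A linear counterpart of this fact is \cite[Lemma 3.2]{CLP24}. A negative lower bound is absorbed by slowly shrinking the target.

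\item A bound on areas does not bound the gradient, and the maximum principle gives no uniform bound because $\int_0dt/t$ diverges. We show that the curvature term in the evolution of the gradient is compensated by the decay of the area of the graph (Lemma \ref{lem-slope} and Proposition \ref{prop-grad}).

\item In Section \ref{sec-noncol} we run the flow in both directions, assuming positive injectivity radius. The failure of the two maps to preserve volume satisfies a \emph{linear} Gronwall inequality on balls. This treats noncompact manifolds and negative lower bounds at once.

\item Section \ref{sec-col} removes the assumption on the injectivity radius by lifting both flows to exponential charts. Section \ref{sec-cones} deals with cones.
\end{enumerate}

\section{Area non-increasing deformations}\label{sec-mcf}

\subsection{Notations and basic estimates}

Until the end of Section \ref{sec-col}, $g(t)$ and $h(t)$ are as in Theorem \ref{theo-II}. After rescaling and slowing down time, we assume that they are defined on $(0,1]$ and solve
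$$\partial_tg=-\Ric(g),\qquad\partial_th=-\Ric(h).$$
We identify $M$ and $N$ as sets by means of $\phi$, without assuming that their smooth structures agree. The common initial distance is denoted by $d$, and its balls by $B(p,r)$. The letters $C,c$ denote positive constants depending only on $n,\alpha,\kappa$ and on the constant in (\ref{inj}) below. We state the following facts for $g$; they hold for $h$ as well.

Let $K_{ik}$ be the sectional curvatures of an orthonormal basis, with $K_{ii}=0$. For $i\ne k$ we have $\Ric_{ii}+\Ric_{kk}=2K_{ik}+\sum_{l\ne i,k}(K_{li}+K_{lk})$. The bound on $\Ric_2$ therefore gives
\begin{equation}\label{alg}
\Ric\ge-C,\qquad 2K_{ik}\le\Ric_{ii}+\Ric_{kk}+(n-2)\kappa.
\end{equation}
The flow equation, Shi's estimates \cite{Shi89} and \cite[Lemma 3.1]{ST21} give, for $\theta\le t$,
\begin{gather}
cg(t)\le g(\theta)\le(t/\theta)^Cg(t),\qquad|\nabla^\ell\Rm(g(t))|\le C_\ell t^{-1-\ell/2},\label{equiv}\\
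d-C\sqrt t\le d_{g(t)}\le e^{Ct}d.\label{dist}
\end{gather}
By the Bishop--Gromov inequality, for $r\le1$ and $L\ge1$,
\begin{equation}\label{vol}
\mu_{g(t)}(B(p,r))\le Cr^n,\qquad B(p,Lr)\text{ is covered by $C(L)$ balls of radius $r$.}
\end{equation}

\emph{In Sections \ref{sec-mcf} and \ref{sec-noncol} we assume that $g(1)$ and $h(1)$ have positive injectivity radius.} By (\ref{equiv}) and (\ref{dist}), the $g(t)$-balls of radius $C$ then have volume at least $c$. Bishop--Gromov and \cite{CGT82} give
\begin{equation}\label{inj}
\inj(g(t))\ge c\sqrt t,\qquad\inj(h(t))\ge c\sqrt t.
\end{equation}

Fix a smooth function $\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{lem-cut}
For $p\in M$ and $R\le1$ there is a smooth function $\Phi:M\times(0,R^2]\to[0,1]$, equal to $1$ on $B(p,R)$ and to $0$ outside $B(p,CR)$, such that
$$|\nabla\Phi|^2\le\frac{C\Phi}{R^2},\qquad|\partial_t\Phi|+|\nabla^2\Phi|\le\frac{C}{R\sqrt t}.$$
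\end{lemma}

\begin{proof}
Let $\rho(x,t)$ be the mean of $d(p,\cdot)$ for the measure $\chi(d_{g(t)}(x,\cdot)^2/c^2t)\,\mu_{g(t)}$, with $c$ small. By (\ref{dist}), $d(p,\cdot)$ oscillates by at most $C\sqrt t$ on the support of this measure. By (\ref{equiv}) and (\ref{inj}), it follows that
$$|\rho-d(p,\cdot)|\le C\sqrt t,\qquad|\nabla\rho|\le C,\qquad|\partial_t\rho|+|\nabla^2\rho|\le C/\sqrt t.$$
Take $\Phi=\chi(\rho/LR)^2$ with $L$ a large constant.
\end{proof}

\subsection{The flow of graphs}

Let $\Lambda\ge1$ be a constant to be chosen in Section \ref{sec-noncol}, and put $T_\Lambda=\min\{c,1/\Lambda\}$ with $c$ small. Let $\e\in(0,T_\Lambda)$ be small, and let $0<t_0\le\tau_0\le\e^6$. \emph{The constants $C,c$ never depend on $\Lambda,\e,t_0,\tau_0$.} On $[0,T_\Lambda]$ define
$$\sigma(t)=\e\Big(1+\Lambda t+\frac{4n\kappa t}{t+\e}\Big).$$
Then
\begin{equation}\label{sigma}
\e\le\sigma\le C\e,\qquad t\sigma'\le C\e,\qquad\sigma'\ge\Lambda\e,\qquad\sigma'\ge n\kappa\ \text{ on }[0,\e].
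\end{equation}
Let $\tau$ solve $\tau'=e^{2\sigma}$ with $\tau(t_0)=\tau_0$, so that $t\le\tau(t)\le\tau_0+(1+C\e)t$. For $t\in[t_0,T_\Lambda]$ set
$$\hat h(t)=e^{-2\sigma(t)}h(\tau(t)),\qquad\hat g(t)=e^{-2\sigma(t)}g(\tau(t)).$$
These metrics have bounded geometry at scale $\sqrt t$, and $\Ric_2\ge-2\kappa$. Moreover
\begin{equation}\label{hat}
\partial_t\hat h=-\Ric(\hat h)-2\sigma'\hat h,\qquad e^{-C\eta}h\le\hat h\le e^{C\eta}h,\qquad\eta(t):=\e+\frac{\tau_0}{t},
\end{equation}
and likewise for $\hat g$. We consider maps $u_t:(M,g(t))\to(N,\hat h(t))$ solving
\begin{equation}\label{mcf}
\partial_tu=\gamma^{ij}(\nabla du)_{ij},\qquad\gamma=g+u^*\hat h.
\end{equation}
This says that the graph $\Sigma_t$ of $u_t$ moves with normal velocity equal to its mean curvature $H$ in $(M\times N,G)$, where $G=g\oplus\hat h$.

A solution on $[t_0,t_1]$ is \emph{regular} if $\nabla^\ell du$ is bounded for each $\ell\ge0$. Every initial map with bounded derivatives generates a regular solution for a short time. Indeed, if we write $u=\exp_{u_{t_0}}\xi$, then (\ref{mcf}) becomes a quasilinear system for $\xi$ with scalar, uniformly elliptic principal part. It is solved by the contraction principle and Schauder estimates in exponential charts.

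Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the singular values of $du$ at a point, with orthonormal bases such that $du(a_i)=\lambda_ib_i$. The map is \emph{area non-increasing} if $\lambda_1\lambda_2\le1$ everywhere. Put
$$c_i=(1+\lambda_i^2)^{-1/2},\qquad s_i=\lambda_ic_i,\qquad S_i=c_i^2-s_i^2,\qquad W_i=2c_is_i.$$
The vectors $e_i=c_ia_i+s_ib_i$ and $\nu_i=-s_ia_i+c_ib_i$ form orthonormal bases of the tangent and normal spaces of $\Sigma_t$. We write $A^j_{ik}=\langle A(e_i,e_k),\nu_j\rangle$ for the second fundamental form.

The restriction $S$ of $g\oplus(-\hat h)$ to $\Sigma_t$ is diagonal in the basis $(e_i)$, with eigenvalues $S_1\le\dots\le S_n$. Since $S_i+S_j=2c_i^2c_j^2(1-\lambda_i^2\lambda_j^2)$, the map is area non-increasing exactly when $S_1+S_2\ge0$. Since $g\oplus(-\hat h)$ is parallel,
\begin{equation}\label{gradS}
\nabla_kS_{ij}=-W_jA^j_{ik}-W_iA^i_{jk}.
\end{equation}

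Let $\Box=\partial_t-\Delta_{\Sigma_t}$, where the time derivative follows the normal motion and, for tensors, is taken in an evolving orthonormal frame. Let $K^g_{ik}$ and $K^h_{ik}$ be the sectional curvatures of $g$ on $a_i\wedge a_k$ and of $\hat h$ on $b_i\wedge b_k$. For arbitrary evolving metrics $g$ and $\hat h$, the pointwise computation of \cite{TW04} and \cite[Lemma 3.1]{LTW23} gives
$$\Box S_{ii}=2\sum_{j,k}(S_i+S_j)(A^j_{ik})^2+W_i^2\Big(\sum_k(c_k^2K^g_{ik}-s_k^2K^h_{ik})+\frac{\partial_tg(a_i,a_i)-\partial_t\hat h(b_i,b_i)}2\Big).$$
From now on put $K_{ik}=K^g_{ik}+K^h_{ik}$. As $c_k^2-\frac12=\frac12-s_k^2=\frac12S_k$, our evolution equations turn this into
\begin{equation}\label{evoS}
\Box S_{ii}=2\sum_{j,k}(S_i+S_j)(A^j_{ik})^2+W_i^2\Big(\frac12\sum_kS_kK_{ik}+\sigma'\Big).
\end{equation}

\begin{prop}\label{prop-pres}
Let $u$ be a regular solution on a time interval on which $\sigma'\ge n\kappa\max_k|S_k|$. If $u$ is area non-increasing initially, it remains so on this interval.
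\end{prop}

\begin{proof}
In this proof the constants $C'$ may depend on the solution. Let $m=S_1+S_2$ and consider a point where $m<0$. Extend $e_1,e_2$ by parallel transport. Then $\tilde m=S_{11}+S_{22}$ is a smooth upper barrier for $m$ at this point.

Since $\lambda_1\lambda_2>1$ and $du$ is bounded, $W_1,W_2\ge1/C'$. Since $W_i^2=1-S_i^2$, we get $|W_1-W_2|\le C'|m|$. By (\ref{gradS}), it follows that $|A^1_{1k}+A^2_{2k}|\le C'(|m|+|\nabla\tilde m|)$.

Add up (\ref{evoS}) for $i=1,2$. In the first sum, the terms with $j\ne i$ are at least $-C'|m|$, because $S_i+S_j\ge m$. The terms with $j=i$ are
$$4\sum_k\Big(S_1\big[(A^1_{1k})^2-(A^2_{2k})^2\big]+m(A^2_{2k})^2\Big)\ge-C'(|m|+|\nabla\tilde m|).$$
Up to an error $C'|m|$, the remaining terms equal
$$W_1^2\Big(\frac m2K_{12}+\frac12\sum_{k\ge3}S_k(K_{1k}+K_{2k})+2\sigma'\Big).$$
For $k\ge3$ we have $S_k\ge m/2$ and $K_{1k}+K_{2k}\ge-3\kappa$. Hence $S_k(K_{1k}+K_{2k})\ge-3\kappa|S_k|-C'|m|$, and the assumption on $\sigma'$ gives
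$$\Box\tilde m\ge-C'(|m|+|\nabla\tilde m|).$$
Let $\rho\ge1$ be a proper function on $M$ with bounded gradient and Hessian \cite[Theorem 3.6]{Shi97}. If $L$ is large, the last inequality prevents $m+\delta e^{Lt}\rho$ from having a first zero, for any $\delta>0$. Let $\delta\to0$.
\end{proof}

\subsection{A priori estimates}

In this subsection $u$ is a regular, area non-increasing solution on $[t_0,t_1]$, $t_1\le T_\Lambda$, and $u_{t_0}$ is $1$-Lipschitz. Set
$$v=\prod_ic_i^{-1},\qquad\mathcal R=\tr_{\Sigma_t}\Ric(G)=\sum_i\big(c_i^2\Ric^g_{ii}+s_i^2\Ric^{\hat h}_{ii}\big).$$
The quadratic expression in $A$ below is the one found by Wang \cite{Wan02}; for lower bounds of this type compare \cite{JXY13}.

\begin{lemma}\label{lem-slope}
We have $\Box\log v\le-\frac19|A|^2+(n-1)\mathcal R+C$. In a static flat ambient space the last two terms can be omitted.
\end{lemma}

\begin{proof}
Since $\det(1+S)=2^nv^{-2}$,
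$$-2\Box\log v=\sum_i\frac{\Box S_{ii}}{2c_i^2}+\sum_{i,j,k}\frac{(\nabla_kS_{ij})^2}{4c_i^2c_j^2}.$$
Insert (\ref{gradS}) and (\ref{evoS}), and use $S_i+S_j=2(c_i^2-s_j^2)$ and $S_k=1-2s_k^2$. We obtain
$$\Box\log v=-Q-\sum_is_i^2\Big(\frac12\sum_kK_{ik}+\sigma'\Big)+\sum_{i\ne k}s_i^2s_k^2K_{ik},\qquad Q=|A|^2+\sum_{i,j,k}\lambda_i\lambda_jA^j_{ik}A^i_{jk}.$$

Let $B_{ijk}=A^j_{ik}+A^i_{jk}$. For $\mu\in[0,1]$ we have $x^2+y^2+2\mu xy\ge\frac12(x+y)^2$, so $Q\ge\frac14|B|^2$. On the other hand $2A^i_{jk}=B_{ijk}+B_{ikj}-B_{jki}$, so $2|A|\le3|B|$. Thus $Q\ge\frac19|A|^2$.

The second term is at most $C$, by the Ricci lower bound. By (\ref{alg}), the third term is at most
$$\sum_{i\ne k}s_i^2s_k^2\big(\Ric^g_{ii}+\Ric^{\hat h}_{ii}\big)+C.$$
Now $s_i^2s_k^2\le s_i^2$, and also $s_i^2s_k^2\le c_i^2c_k^2\le c_i^2$ because $\lambda_i\lambda_k\le1$. Using the Ricci lower bound again, the third term is at most $(n-1)\mathcal R+C$.
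\end{proof}

\begin{prop}\label{prop-grad}
We have $|du|\le C$ on $M\times[t_0,t_1]$.
\end{prop}

\begin{proof}
On $[t_0,2t_0]$ this follows from $\Box\log v\le C/t$ and the maximum principle. So let $t_*\in(2t_0,t_1]$ and $R=\sqrt{t_*}$.

By Lemma \ref{lem-slope}, the function $F=v^{1/(2n-2)}$ satisfies $\Box F\le(\frac12\mathcal R+C)F$. The area element of $\Sigma_t$ satisfies $\partial_td\mu\le-(|H|^2+\frac12\mathcal R)d\mu$. The two curvature terms cancel. Let $\Phi\ge0$ be a time-dependent function on $M\times N$ whose support meets $\Sigma_t$ in a compact set, and let $\bar\nabla$ be the connection of $G$. Integrating by parts and using $2\langle H,\bar\nabla\Phi\rangle\le|H|^2\Phi+|\bar\nabla^\perp\Phi|^2/\Phi$, we get
\begin{equation}\label{mono}
\frac d{dt}\int_{\Sigma_t}F\Phi\le\int_{\Sigma_t}F\,(\mathcal D\Phi+C\Phi),\qquad\mathcal D\Phi:=\partial_t\Phi+\tr_{\Sigma_t}\bar\nabla^2\Phi+\frac{|\bar\nabla^\perp\Phi|^2}{\Phi}.
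\end{equation}

We first apply this to the functions of Lemma \ref{lem-cut}. Let $I(t)$ be the supremum over $p$ of the integral of $F$ over the part of $\Sigma_t$ lying above $B(p,R)$. It is bounded since $u$ is regular. By (\ref{vol}) and the initial Lipschitz bound,
$$I(t)\le CR^n+C\int_{t_0}^t\frac{I(\theta)}{R\sqrt\theta}\,d\theta,\qquad t\le R^2.$$
Gronwall's lemma gives $I\le CR^n$ on $[t_0,t_*]$.

We next derive a pointwise bound, using Huisken's kernel \cite{Hui90} and a device from \cite{Ham93}. Fix $\bx_0\in\Sigma_{t_*}$ and rescale so that $cR$ becomes $1$, with $c$ small. On $[t_*-1,t_*]$ the metric $G$ now has bounded curvature, bounded time derivative, and injectivity radius at least $3$. Let
$$\varrho=d_{G(t)}(\bx_0,\cdot),\qquad\theta=t_*-t,\qquad\Psi=\theta^{-n/2}e^{-\varrho^2/4\theta}.$$
On $\{\varrho\le2\}$,
$$\mathcal D\Psi=\frac{2n-\tr_{\Sigma_t}\bar\nabla^2\varrho^2-\partial_t\varrho^2}{4\theta}\,\Psi\le C\frac{\varrho^2}\theta\Psi\le C|\log\theta|\Psi+C.$$
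For the last step, distinguish whether or not $\varrho^2/\theta\le4n|\log\theta|$. Take $\Phi=\chi(\varrho)^2\Psi$ in (\ref{mono}). The terms involving derivatives of $\chi$ are bounded, and the integral of $F$ over $\Sigma_t\cap\{\varrho\le2\}$ is bounded by the first step. Therefore
$$\frac d{dt}\int_{\Sigma_t}F\Phi\le C(1+|\log\theta|)\int_{\Sigma_t}F\Phi+C.$$
The integral is at most $C$ at $\theta=1$, and it tends to $(4\pi)^{n/2}F(\bx_0)$ as $\theta\to0$. Hence $F(\bx_0)\le C$.
\end{proof}

\begin{prop}\label{prop-der}
For every $\ell\ge1$ we have $|\nabla^\ell du|\le C_\ell(t-t_0)^{-\ell/2}$. In particular $|\partial_tu|\le C(t-t_0)^{-1/2}$.
\end{prop}

\begin{proof}
By Schauder estimates it suffices to treat $\ell=1$. Suppose that $\sup(t-t_0)|\nabla du|^2\to\infty$ along a sequence of solutions. Choose points where at least half of the supremum is attained, and rescale so that $|\nabla du|=1$ there. Then $|\nabla du|\le2$ on backward time intervals whose length tends to infinity, and the ambient metrics become static and flat.

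By Proposition \ref{prop-grad} and Schauder estimates, a subsequence converges to an area non-increasing solution $u:\RR^n\times(-\infty,0]\to\RR^n$. Its derivatives of order at least one are bounded, and $|D^2u|(0,0)=1$. We show that this is impossible.

Fix $\bx_0\in\Sigma_0$ and let $\Psi=(4\pi|t|)^{-n/2}e^{-|\bx-\bx_0|^2/4|t|}$. Huisken's formula \cite{Hui90} reads
$$\frac d{dt}\int_{\Sigma_t}\psi\Psi=\int_{\Sigma_t}\Big(\Box\psi-\psi\Big|H+\frac{(\bx-\bx_0)^\perp}{2|t|}\Big|^2\Big)\Psi.$$
With $\psi=1$ it gives $\int_{\Sigma_t}\Psi\ge1$, and the gradient bound gives $\int_{\Sigma_t}\Psi\le C$. With $\psi=\log v$, Lemma \ref{lem-slope} gives $\int_{-\infty}^0\int_{\Sigma_t}|A|^2\Psi<\infty$. So there are times $t_j\to-\infty$ with $|t_j|\int_{\Sigma_{t_j}}|A|^2\Psi\to0$.

The sets $|t_j|^{-1/2}(\Sigma_{t_j}-\bx_0)$ are graphs of uniformly Lipschitz maps $u_j$. Their Gaussian areas are at least $1$, so $u_j(0)$ is bounded. Hence $D^2u_j\to0$ in $L^2_{loc}$, and a subsequence converges to an affine map, locally uniformly and in $W^{1,2}_{loc}$. An affine plane has Gaussian area at most $1$.

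By monotonicity, $\int_{\Sigma_t}\Psi\equiv1$, so $H=-(\bx-\bx_0)^\perp/2|t|$. This holds for every $\bx_0\in\Sigma_0$. The difference of any two points of $\Sigma_0$ therefore lies in a fixed tangent plane of $\Sigma_{-1}$. Thus $\Sigma_0$ is a plane, a contradiction.
\end{proof}

Let $J=\prod_i\lambda_i$ be the Jacobian of $u$. Then $J\le1$. The next estimate is linear in $1-J$, and it is where $n\ge3$ is used.

\begin{prop}\label{prop-lin}
For $x\in M$ and $t\in[4t_0,t_1]$,
$$\Big(\max_i|\lambda_i-1|+\sqrt t\,|\partial_tu|\Big)(x,t)\le C\e+\frac C{t^{1+n/2}}\int_{t/2}^t\int_{B(x,C\sqrt t)}(1-J)\,d\mu_{g(\theta)}\,d\theta.$$
\end{prop}

\begin{proof}
Rescale so that $t=1$. Let $\mathcal Q_r=B_{g(1)}(x,r)\times[1-r^2,1]$, where $r$ is a small constant. The left-hand side is bounded by Propositions \ref{prop-grad} and \ref{prop-der}, so we may assume that $\int_{\mathcal Q_{2r}}(1-J)$ is as small as we like. By the same propositions $J$ is uniformly Lipschitz on $\mathcal Q_{2r}$. Hence $1-J$ is uniformly small on $\mathcal Q_r$.

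The numbers $\log\lambda_i\lambda_j$, $i<j$, are nonpositive and have sum $(n-1)\log J$. For distinct $i,j,l$ we have $\lambda_i^2=(\lambda_i\lambda_j)(\lambda_i\lambda_l)/(\lambda_j\lambda_l)$. It follows that $|\lambda_i-1|\le C(1-J)$. So on $\mathcal Q_r$ the tensors $k=u^*\hat h$ and $q=k-g$ satisfy
$$|q|\le C(1-J)\le\tfrac12.$$

In particular $k$ is a metric, and $\nabla du=du(\Gamma(k)-\Gamma(g))$. Thus $\partial_tu=du(Z)$, where
$$Z=\gamma^{ij}(\Gamma(k)-\Gamma(g))_{ij}=\tfrac12Z_0+q*\nabla q,\qquad Z_0=k^{ij}(\Gamma(k)-\Gamma(g))_{ij}.$$
We have $\partial_tk=-\Ric(k)+\Li_Zk-2\sigma'k$. The usual expansion of the Ricci--DeTurck operator \cite[Lemma 2.1]{Shi89} is
$$-2\Ric(k)+\Li_{Z_0}k=-2\Ric(g)+k^{ij}\nabla_i\nabla_jq+\Rm(g)*q+\nabla q*\nabla q.$$
Since $\nabla q$ and $\nabla^2q$ are bounded, (\ref{sigma}) gives
$$\big|(\partial_t-\tfrac12\Delta_g)q\big|\le C(|q|+|\nabla q|+\e)\quad\text{on }\mathcal Q_r.$$
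Interior $L^p$ estimates and interpolation yield $(|q|+|\nabla q|)(x,1)\le C\|q\|_{L^1(\mathcal Q_r)}+C\e$. Finally $|\partial_tu|\le C|\nabla q|$.
\end{proof}

\section{Uniqueness: the noncollapsed version}\label{sec-noncol}

\subsection{Comparison of volumes}

We now flow in both directions. Let $\bar u_t:(N,h(t))\to(M,\hat g(t))$ solve the analogue of (\ref{mcf}), and let $\bar J$ be its Jacobian. All the results of Section \ref{sec-mcf} apply to $\bar u$.

\begin{defn}
An \emph{$\e$-pair} consists of times $0<t_0\le\tau_0\le\e^6$ and smooth maps $u_{t_0}:M\to N$ and $\bar u_{t_0}:N\to M$ with bounded derivatives such that
$$u_{t_0}^*h(\tau_0)\le e^{2\e}g(t_0),\qquad\bar u_{t_0}^*g(\tau_0)\le e^{2\e}h(t_0).$$
Each map is also required to be joined to the identity by a homotopy that moves points a $d$-distance at most $C\sqrt{\tau_0}$.
\end{defn}

Since $\sigma\ge\e$, these maps are $1$-Lipschitz into $\hat h(t_0)$ and $\hat g(t_0)$. Suppose that they generate regular, area non-increasing solutions on $[t_0,t_1]$. Integrating the bound on $|\partial_tu|$ from Proposition \ref{prop-der} and using (\ref{dist}), we see that
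\begin{equation}\label{disp}
\text{$u_t$ and $\bar u_t$ are joined to the identity by homotopies moving points at most $C\sqrt{t+\tau_0}$.}
\end{equation}

\begin{prop}\label{prop-vol}
In this situation there is a constant $C_1$, independent of $\Lambda$ and $\e$, such that both maps satisfy
$$\max_i|\lambda_i-1|+\max_i|S_i|+\sqrt t\,|\partial_tu|\le C_1\e,\qquad t\in[\e,t_1].$$
\end{prop}

\begin{proof}
Fix $R$ with $R^2\in[\e,t_1]$. On the set $M=N$ consider the nonnegative measures
$$\zeta_t=(1-J)\mu_{g(t)}+(1-\bar J)\mu_{h(t)}.$$
Define
$$E(t)=R^{-n}\sup_p\zeta_t(B(p,R)),\qquad E^*(t)=\sup_{[t/2,t]}E.$$
By (\ref{vol}), $E\le C$.

\begin{claim}\label{claim-E}
For $t\in[4\tau_0,R^2]$,
$$E(t)\le C\Big(\e+\sqrt{\tau_0/t}+\mathcal I(t)\Big),\qquad\mathcal I(t):=\frac1R\int_{4\tau_0}^t\frac{E^*(\theta)}{\sqrt\theta}\,d\theta.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-E}]
Let $w_t=\bar u_t\circ u_t$, viewed as a map from $(M,g(t))$ to itself. By (\ref{hat}) and $\bar J\le1$, its Jacobian is at most $J+C\eta(t)$.

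Let $\Phi$ be as in Lemma \ref{lem-cut}. By (\ref{disp}), $w_t$ is joined to the identity by a homotopy moving points at most $CR$. By degree theory modulo $2$, each point of the support of $\Phi$ has a preimage, which lies in $B(p,CR)$. The area formula gives
$$\int\Phi\,d\mu_{g(t)}\le\int(\Phi\circ w_t)J\,d\mu_{g(t)}+C\eta R^n.$$
Consequently
\begin{equation}\label{area}
\int_{B(p,R)}(1-J)\,d\mu_{g(t)}\le C\eta R^n+\frac CR\int_{B(p,CR)}d_{g(t)}(w_t(x),x)\,d\mu_{g(t)}(x).
\end{equation}

By (\ref{disp}) at time $4\tau_0$, together with (\ref{equiv}) and (\ref{dist}),
$$d_{g(t)}(w_t(x),x)\le C\sqrt{\tau_0}+C\int_{4\tau_0}^t|\partial_\theta w|_{g(\theta)}(x)\,d\theta.$$
Proposition \ref{prop-grad} gives $|\partial_\theta w|\le C(|\partial_\theta u|+|\partial_\theta\bar u|\circ u_\theta)$. By Proposition \ref{prop-lin} and (\ref{disp}),
$$\sqrt\theta\,|\partial_\theta w|(x)\le C\e+\frac C{\theta^{1+n/2}}\int_{\theta/2}^\theta\zeta_{\theta'}\big(B(x,C\sqrt\theta)\big)\,d\theta'.$$
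Integrate this over $B(p,CR)$ against $\mu_{g(t)}$. By Fubini's theorem and both parts of (\ref{vol}), the result is at most $CR^n(\e+E^*(\theta))$.

We insert this in (\ref{area}), use $\sqrt t\le R$, and add the same estimate with $M$ and $N$ exchanged. This proves the claim.
\end{proof}

As $\mathcal I$ is nondecreasing and $E$ is bounded, the claim implies
$$E^*(t)\le C\big(\e+(\tau_0/t)^{1/4}+\mathcal I(t)\big),\qquad t\in[4\tau_0,R^2].$$
We have $\int_0^{R^2}\frac{d\theta}{R\sqrt\theta}=2$ and $\int_0^{R^2}(\tau_0/\theta)^{1/4}\frac{d\theta}{R\sqrt\theta}=4(\tau_0/R^2)^{1/4}\le4\e$. Gronwall's lemma gives $\mathcal I(R^2)\le C\e$, hence $E^*(R^2)\le C\e$. We conclude by Proposition \ref{prop-lin} at time $R^2$, noting that $|S_i|\le C|\lambda_i-1|$.
\end{proof}

\begin{theo}\label{theo-pair}
If an $\e$-pair exists for every small $\e$, then the conclusion of Theorem \ref{theo-II} holds.
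\end{theo}

\begin{proof}
Choose $\Lambda=1+n\kappa C_1$. We claim that an $\e$-pair generates regular, area non-increasing solutions on all of $[t_0,T_\Lambda]$.

Suppose that such solutions are given up to a time $t_1<T_\Lambda$. By Propositions \ref{prop-grad} and \ref{prop-der}, they extend to $t_1$, and then slightly beyond $t_1$, as regular solutions. The condition $\sigma'\ge n\kappa\max|S_k|$ holds on the extension. Indeed, before time $\e$ it follows from (\ref{sigma}) and $|S_k|\le1$. If $t_1\ge\e$, it holds at $t_1$ with the uniform margin $\e$, by (\ref{sigma}) and Proposition \ref{prop-vol}, so it persists for a short time. By Proposition \ref{prop-pres} the extensions are area non-increasing. This proves the claim.

Fix $t\in(0,T_\Lambda]$ and let $\e<t$. By Proposition \ref{prop-vol} and (\ref{hat}), the map $u_t:(M,g(t))\to(N,h(t))$ is $(1+C\e)$-Lipschitz. By (\ref{disp}) at time $\e$ and the bound on $|\partial_tu|$ afterwards,
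$$d_{h(t)}(u_t(x),x)\le C\sqrt\e.$$
Letting $\e\to0$, we find that $\phi:(M,g(t))\to(N,h(t))$ is $1$-Lipschitz. By symmetry, so is its inverse.

By the Myers--Steenrod theorem, $\phi$ is smooth and $\phi^*h(t)=g(t)$. For $t\ge T_\Lambda$ the same identity follows from the uniqueness of complete Ricci flows with bounded curvature \cite{CZ06}.
\end{proof}

\subsection{Construction of the initial maps}

The next lemma adapts the smoothing of \cite[Section 4]{FLS26}. We replace the Euclidean embedding used there by a center of mass \cite{Kar77}.

\begin{lemma}\label{lem-smooth}
Let $(M,g)$ and $(N,h)$ be complete, with bounded curvature and bounded derivatives of the curvature. Assume $|\Rm(h)|\le C$ and $\inj(h)\ge c$. Let $\phi:M\to N$ be continuous, with
$$d_h(\phi(x),\phi(z))\le(1+C\e^2)\,d_g(x,z)+C\e^5.$$
Let $P\psi(x)=\int\psi(z)P(x,dz)$ be given by probability measures on $M$. Assume that $P$ maps bounded continuous functions continuously into $C^\ell_b(M)$ for every $\ell$, and that
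$$\int d_g(x,z)P(x,dz)\le C\e^3,\qquad|\nabla P\psi|\le(1+C\e^2)\Lip\psi,\qquad|\nabla P\psi|\le C\e^{-3}\sup|\psi|.$$
If $\e$ is small, there is a smooth map $u:M\to N$ with bounded derivatives such that $d_h(u,\phi)\le C\e^3$ and $\Lip u\le1+C\e^2$.
\end{lemma}

\begin{proof}
Let $b\ge0$ be a smooth function on $[0,\infty)$ with $b(r)=r$ on $[0,1]$, $b=0$ on $[3,\infty)$ and $|b'|\le1$. The map $\beta(\xi)=\e\,b(|\xi|/\e)\,\xi/|\xi|$ is $1$-Lipschitz. Define $V(y,y')=\beta(\exp_y^{-1}y')\in T_yN$, extended by zero.

By Rauch and Hessian comparison, $V(y,\cdot)$ is $(1+C\e^2)$-Lipschitz and $|\nabla_yV|\le C$. Moreover $|\nabla_yV+\Id|\le C\e^2$ where $d_h(y,y')<\e$. Set
$$Y(x,y)=\int V(y,\phi(z))\,P(x,dz).$$

We have $\int d_h(\phi(x),\phi(z))P(x,dz)\le C\e^3$. Hence $|Y(x,\phi(x))|\le C\e^3$, and the set of $z$ with $d_h(\phi(x),\phi(z))\ge\e/2$ has measure at most $C\e^2$. It follows that $|\nabla_yY+\Id|\le C\e^2$ on the convex ball $B_h(\phi(x),\e/2)$. So $Y(x,\cdot)$ has a unique zero $u(x)$ in this ball, at distance at most $C\e^3$ from the center. By the implicit function theorem, $u$ is smooth with bounded derivatives.

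It remains to prove $|\nabla_xY|\le1+C\e^2$ in operator norm. For a unit vector $\xi\in T_yN$, let $\psi(z)=\langle\xi,V(y,\phi(z))\rangle$. Then $|\psi(z)-\psi(z')|\le Ld_g(z,z')+C\e^5$ with $L=1+C\e^2$. The function
$$\psi_1=\inf_{z'}\big(\psi(z')+Ld_g(\cdot,z')\big)$$
is $L$-Lipschitz, and $0\le\psi-\psi_1\le C\e^5$. Therefore
$$|\nabla P\psi|\le|\nabla P\psi_1|+|\nabla P(\psi-\psi_1)|\le1+C\e^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-II} when $\inj(g(1))$ and $\inj(h(1))$ are positive]
Take $\tau_0=\e^6$ and $t_0=\e^{10}\tau_0$. Apply Lemma \ref{lem-smooth} to the identity map from $(M,\tau_0^{-1}g(t_0))$ to $(N,\tau_0^{-1}h(\tau_0))$. The assumption on distances follows from (\ref{dist}).

For $P$ take the heat semigroup of $\tau_0^{-1}g(t_0)$ at time $\e^6$. Since $\Ric\ge-C$, the moment bound follows from Laplacian comparison, and the two gradient bounds are the Bakry--\'Emery estimates.

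The resulting map is joined to the identity by short geodesics of $h(\tau_0)$. By (\ref{dist}) this homotopy moves points at most $C\sqrt{\tau_0}$. Exchanging $M$ and $N$ we obtain an $\e$-pair, and Theorem \ref{theo-pair} applies.
\end{proof}

\section{Uniqueness: the collapsed version}\label{sec-col}

We now drop the assumption on the injectivity radius. The point is that an exponential chart at the final time unwraps both flows at all small times.

\subsection{Charts}

For $p\in M$, let $U_p\subset T_pM$ be the ball of radius $r_0$, and let $\pi_p:U_p\to M$ be the exponential map of $g(1)$. We choose $r_0=r_0(n,\alpha)$ so small that $\pi_p^*g(1)$ is within a factor $2$ of the Euclidean metric, and has injectivity radius at least $r_0/4$ on the ball of radius $r_0/2$.

Pull back $g(t)$ and $h(t)$ to $U_p$, each with its own smooth structure, and keep the same names. Let $d$ also denote the length metric on $U_p$ for which $\pi_p$ preserves lengths. Write $B_p(r)$ for the $d$-ball of radius $r$ around the origin.

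\begin{lemma}\label{lem-chart}
There are $r,T_0>0$, depending only on $n,\alpha,\kappa$, such that the following holds for every $p$.
\begin{enumerate}
\item The ball $B_p(20r)$ is relatively compact in $U_p$. If $z\in B_p(5r)$ and $q=\pi_p(z)$, there is a homeomorphism $B_q(5r)\to B(z,5r)$ that commutes with the projections and sends the origin to $z$.
\item For $t\le T_0$, both lifted flows satisfy (\ref{dist}) and (\ref{inj}) on $B_p(4r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $g(1)$-length of a curve is at most $C$ times its $d$-length. This gives the first assertion if $r\ll r_0$. The homeomorphism is the exponential map of $\pi_p^*g(1)$ at $z$.

(2) We argue for $h$; the proof for $g$ is the same. The bound $d_{h(t)}\le e^{Ct}d$ follows by comparing lengths.

There is a $\rho>0$, depending on $p$, such that $\pi_p$ maps each $d$-ball of radius $\rho$ centered in $B_p(19r)$ isometrically onto a ball of $M$. Cut a curve into pieces of $h(\theta)$-length at most $\rho/2$, and apply (\ref{dist}) in $N$ to each piece. This shows that $d_{h(\theta)}\to d$ on $B_p(5r)$ as $\theta\to0$. It also shows that, for small $\theta$, the $h(\theta)$-balls of radius $12r$ centered in $B_p(5r)$ are relatively compact.

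The shrinking balls lemma \cite[Corollary 3.3]{ST22} needs no completeness. If $B_{h(\theta)}(z,R)$ is relatively compact and $|\Rm(h(t))|\le\alpha/t$, it gives $B_{h(t)}(z,R-C\sqrt t)\subset B_{h(\theta)}(z,R)$ for $t\ge\theta$. Letting $\theta\to0$, we obtain (\ref{dist}) on $B_p(5r)$, together with the corresponding inclusions of balls.

Let $z\in B_p(4r)$. Apply these inclusions to $g$ at a fixed small time, and use (\ref{equiv}). We find that $B(z,r)$ contains the closed Euclidean ball $D$ of center $z$ and some uniform radius $\delta$. The linear coordinates $x^a$ of $T_pM$ satisfy
$$|x^a(z')-x^a(z'')|\le Cd(z',z'')\le Cd_{h(t)}(z',z'')+C\sqrt t\qquad\text{on }D.$$
By inf-convolution there is a map $D\to\RR^n$ which is $C$-Lipschitz for $h(t)$ and $C\sqrt t$-close to the inclusion. For $t\le T_0$ small, its image contains a ball of radius $\delta/2$, by degree theory. Thus $\mu_{h(t)}(B(z,r))\ge c$. Now (\ref{inj}) follows from Bishop--Gromov and \cite{CGT82}.
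\end{proof}

Consider a homotopy starting at the identity. We now measure how far it moves $p$ by lifting the track of $p$ to $U_p$, starting from the origin. If all these displacements are less than $r$, then by Lemma \ref{lem-chart}(1) the whole homotopy lifts to $B_p(2r)$, compatibly with the identifications between charts. We understand the definition of an $\e$-pair in this sense.

\begin{prop}\label{prop-pair}
With this convention, Theorem \ref{theo-pair} holds with no assumption on the injectivity radius.
\end{prop}

\begin{proof}
We solve (\ref{mcf}) on $M$ and $N$ as before. Short-time existence, the maximum principle, Proposition \ref{prop-pres} and Lemma \ref{lem-slope} do not use (\ref{inj}).

The remaining estimates, namely Propositions \ref{prop-grad}, \ref{prop-der}, \ref{prop-lin} and \ref{prop-vol}, take place on balls of radius at most $C\sqrt{T_\Lambda}$. Decrease the constant $c$ in $T_\Lambda$ so that these radii are less than $r/2$ and $\tau(T_\Lambda)\le T_0$. We add to the continuity argument of Theorem \ref{theo-pair} the open condition that the homotopies from the identity to $u_t$ and $\bar u_t$ move points less than $r$.

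While this condition holds, we carry out the four proofs for the lifted maps, reading $B_p(R)$ for $B(p,R)$. Lemma \ref{lem-chart}(2) supplies (\ref{dist}) and (\ref{inj}), hence also (\ref{vol}) and Lemma \ref{lem-cut}, on the balls involved. Different centers interact only when a ball of radius $CR$ is covered by balls of radius $R$, in the estimates of $I$ and $E$. By Lemma \ref{lem-chart}(1), each of these smaller balls is a copy of some $B_q(R)$. So the suprema over centers close up as before. The degree argument in Claim \ref{claim-E} is local, and applies to the lift of $w_t$ on $B_p(r)$.

In particular (\ref{disp}) holds for the lifts. It bounds the displacements by $r/2$, so the added condition never fails. The end of the proof of Theorem \ref{theo-pair} is unchanged.
\end{proof}

\subsection{Proof of Theorem \ref{theo-II}}

It remains to find $\e$-pairs.

\begin{claim}\label{claim-blow}
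For each $L>0$, the supremum of $t^{-1/2}|d_{g(t)}-d_{h(t)}|$ over $B_p(L\sqrt t)\times B_p(L\sqrt t)$ tends to $0$ as $t\to0$, uniformly in $p$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-blow}]
Suppose that the claim fails along points $p_j$ and times $t_j\to0$. Rescale both flows on $B_{p_j}(r)$ parabolically by $1/t_j$. By Lemma \ref{lem-chart} and Hamilton's compactness theorem \cite{Ham95}, they subconverge to complete flows $g_\infty$ and $h_\infty$ on $(0,\infty)$. These limits are controlled and satisfy (\ref{inj}).

In the rescaled charts, (\ref{equiv}) and (\ref{dist}) give $d_{h(1)}\le C(\theta^{-C}d_{g(1)}+\sqrt\theta)$ for all $\theta\le1$, and symmetrically. So the identity maps and their inverses are equicontinuous, and they subconverge to a homeomorphism $\phi_\infty$ between the limits. By (\ref{dist}),
$$|d_{g_\infty(t)}-\phi_\infty^*d_{h_\infty(t)}|\le C\sqrt t.$$
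Thus $\phi_\infty$ is an isometry of the initial conditions. By Section \ref{sec-noncol} it is an isometry at time $1$. This contradicts the choice of $p_j$ and $t_j$.
\end{proof}

Given $\e$, choose $t_0=\tau_0\le\e^6$ so small that the supremum in Claim \ref{claim-blow} is at most $\e^5$ at time $t_0$, for a fixed large $L$. Rescale $g(t_0)$ and $h(t_0)$ by $1/t_0$. In each chart let
$$P\psi(x)=\int_{T_xU_p}\psi(\exp_x\xi)\,\varpi(\xi)\,d\xi,$$
where $\varpi$ is a standard radial mollifier of radius $\e^3$ and $\exp$ refers to the rescaled $g(t_0)$. This operator has the properties required in Lemma \ref{lem-smooth}. The Lipschitz bound follows from Rauch comparison, and the other derivative bounds follow by differentiating the kernel.

With this choice of $P$, the construction of $u(x)$ in Lemma \ref{lem-smooth} involves only a small neighborhood of $x$. It therefore commutes with the identifications between charts, and defines a map $M\to N$. The same is true of the geodesic homotopy to the identity. Exchanging $g$ and $h$, we obtain an $\e$-pair, and Proposition \ref{prop-pair} completes the proof. \qed

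\section{Ricci flows coming out of cones}\label{sec-cones}

We return to the usual normalization $\partial_tg=-2\Ric(g)$.

\subsection{Self-similarity}

For weakly PIC1 flows with Euclidean volume growth, the next proposition was proved by another method in \cite{CLP24}.

\begin{prop}\label{prop-self}
A controlled Ricci flow whose initial condition is a metric cone is the flow of an expander with $\Ric_2\ge0$.
\end{prop}

\begin{proof}
Let $o$ be the vertex, let $r=d_0(o,\cdot)$, and let $\delta_\lambda$ be the dilation of ratio $\lambda$. The flow $\lambda^{-2}g(\lambda^2t)$ is controlled and has initial condition $(M,\lambda^{-1}d_0)$. By Theorem \ref{theo-II}, $\delta_\lambda$ is a diffeomorphism and
\begin{equation}\label{self}
\delta_\lambda^*g(\lambda^2t)=\lambda^2g(t)
\end{equation}
whenever both sides are defined. This extends the flow to all $t>0$. Letting $\lambda\to0$ in (\ref{self}) shows that $\Ric_2\ge0$.

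A continuous one-parameter group of diffeomorphisms is smooth \cite[Chapter V]{MZ55}. Let $V=\frac12\partial_\lambda\delta_\lambda|_{\lambda=1}$. Differentiating (\ref{self}) gives
\begin{equation}\label{sol}
\Li_Vg(t)=g(t)+2t\Ric(g(t)).
\end{equation}
It remains to show that $\omega=g(t)(V,\cdot)$ is exact at $t=1$.

Fix $s\in(0,1)$ and write $\rho_t=d_{g(t)}(o,\cdot)$. Since $\Ric\ge0$, we have $d_{g(s)}\le d_0$, so $|V|_{g(s)}\le r/2\le(\rho_s+C\sqrt s)/2$. We also have $V(o)=0$. Integrating (\ref{sol}) along minimizing geodesics from $o$ gives $\langle V,\nabla\rho_s\rangle\ge\rho_s/2$ almost everywhere. Hence, at time $s$,
$$\big|\omega-d(\rho_s^2/4)\big|^2\le\frac{r^2-\rho_s^2}4\le C\sqrt s\,(\rho_s+\sqrt s).$$
After mollifying $\rho_s^2/4$, we obtain a smooth function of quadratic growth satisfying the same bound. Let $f_s$ be the solution of the heat equation on $[s,1]$ with this initial value and polynomial growth.

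By (\ref{sol}) and the contracted Bianchi identity, $\Delta V+\Ric(V)=0$. So $\omega$ solves $\partial_t\omega=\Delta\omega-\Ric(\omega)$, and so does $df_s$. It follows that
$$(\partial_t-\Delta)|\omega-df_s|^2\le0.$$
We have $\partial_t\rho_t\ge-C/\sqrt t$, and Laplacian comparison holds for $\rho_t$. Therefore $\sqrt{\rho_t^2+t}+C\sqrt t$ is a supersolution of the heat equation in the barrier sense. The maximum principle gives
$$|\omega-df_s|^2\le C\sqrt s\,(\rho_1+1)\qquad\text{at time }1.$$
Letting $s\to0$, we see that $\omega$ is a locally uniform limit of exact forms at time $1$. So $\omega=df$ for some function $f$, and (\ref{sol}) becomes (\ref{egs}).
\end{proof}

\subsection{Proof of Theorem \ref{theo-I}}

Part (1) follows from Theorem \ref{theo-II} and Proposition \ref{prop-self}. Part (2) follows from Theorem \ref{theo-II} and Lemma \ref{lem-egs}.

For (3), take the flow of \cite{ST21,Lai19} with initial condition $C(X)$, recalled in the introduction. By (1) it comes from an expander. Since $\Rm+C\Id$ is weakly PIC1 along this flow, letting $\lambda\to0$ in (\ref{self}) shows that $\Rm$ is weakly PIC1. Uniqueness is (2). \qed

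\subsection{Proof of Corollary \ref{coro-3d}}

In dimension three, $\Ric_2\ge0$ means $\Ric\ge0$. So the map is injective by Theorem \ref{theo-I}(2).

By Lemma \ref{lem-egs}, the asymptotic cone $C(X)$ of such an expander is a noncollapsed limit of manifolds with $\Ric\ge0$, and it is homeomorphic to $\RR^3$. Its link is a noncollapsed $\mathrm{RCD}(1,2)$ space \cite{Ket15}, hence an Alexandrov surface of curvature at least $1$ \cite{LS23}. It is a sphere because the cone is a manifold.

Conversely, let $X$ be such a sphere. We follow the construction described in \cite[Section 1]{DSS22}. The space $X$ is a noncollapsed limit of smooth spheres $X_j$ of curvature at least $1$. By \cite{Der16}, each $C(X_j)$ is the asymptotic cone of an expander with $\Rm\ge0$. The asymptotic volume ratios of these expanders are bounded from below, so their flows satisfy a uniform bound $|\Rm|\le C/t$ \cite{SS13}. A subsequence converges to a controlled flow with $\Rm\ge0$ and initial condition $C(X)$. By Theorem \ref{theo-I}(1), it comes from an expander.

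This proves surjectivity. By injectivity, every expander with $\Ric\ge0$ is one of those just constructed, so it has nonnegative sectional curvature. \qed

\appendix
\section{Soliton equations}

\begin{lemma}\label{lem-egs}
Let $(M^n,g,f)$, $n\ge3$, be an expander with $\Ric_2\ge0$. Then its Ricci flow is controlled, and the initial condition of this flow is the asymptotic cone of $(M,g)$. This is a noncollapsed metric cone, homeomorphic to $\RR^n$.
\end{lemma}

\begin{proof}
Since $\nabla^2f\ge g/2$, the function $f$ is proper and has a unique critical point $o$, and $M$ is diffeomorphic to $\RR^n$. We use the standard identities
$$\nabla\scal=-2\Ric(\nabla f),\qquad|\nabla f|^2+\scal=f+\mathrm{const}.$$
The second shows that $\nabla f$ is complete. The first shows that $\scal$ is nonincreasing along the flow lines of $\nabla f$, all of which come out of $o$. Hence $\scal\le\scal(o)$.

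By (\ref{alg}) with $\kappa=0$, all sectional curvatures are at most $\scal/2$. Since $\Ric_2\ge0$, they are also at least $-\scal/2$. So $g$ has bounded curvature, and the flow $t\varphi_t^*g$ is controlled.

As $\varphi_t$ fixes $o$, the initial condition is the limit of $(M,\sqrt t\,d_g,o)$ as $t\to0$, and it is homeomorphic to $M$. The asymptotic volume ratio of $g$ is positive \cite[Proposition A.2]{Der16}, so this limit is a metric cone \cite{CC96}.
\end{proof}

\begin{thebibliography}{LTW23}

\bibitem[AK22]{AK22} S. Angenent and D. Knopf. Ricci solitons, conical singularities, and nonuniqueness. \emph{Geom. Funct. Anal.} 32, 2022.

\bibitem[BB15]{BB15} R. Bamler and S. Brendle. A comparison principle for solutions to the Ricci flow. \emph{Math. Res. Lett.} 22, 2015.

\bibitem[CC96]{CC96} J. Cheeger and T. Colding. Lower bounds on Ricci curvature and the almost rigidity of warped products. \emph{Ann. of Math.} 144, 1996.

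\bibitem[CGT82]{CGT82} J. Cheeger, M. Gromov and M. Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.} 17, 1982.

\bibitem[CLL26]{CLL26} P.-Y. Chan, L. Lavoyer and M.-C. Lee. Weak stability of Ricci flow with almost WPIC1 curvature. arXiv:2611.16910.

\bibitem[CLP24]{CLP24} P.-Y. Chan, M.-C. Lee and L. Peachey. Expanding Ricci solitons coming out of weakly PIC1 metric cones. arXiv:2404.12755.

\bibitem[CZ06]{CZ06} B.-L. Chen and X.-P. Zhu. Uniqueness of the Ricci flow on complete noncompact manifolds. \emph{J. Differential Geom.} 74, 2006.

\bibitem[Der16]{Der16} A. Deruelle. Smoothing out positively curved metric cones by Ricci expanders. \emph{Geom. Funct. Anal.} 26, 2016. arXiv:1502.07921.

\bibitem[DOS26]{DOS26} A. Deruelle, T. Ozuch and F. Schulze. Non self-similar solutions to the Ricci flow coming out of metric cones. arXiv:2611.16976.

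\bibitem[DSS22]{DSS22} A. Deruelle, F. Schulze and M. Simon. Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds. arXiv:2203.15313.

\bibitem[Flo26]{Flo26} L. Flower. On the uniqueness of Ricci flows from certain Alexandrov spaces. arXiv:2610.03129.

\bibitem[FLS26]{FLS26} L. Flower, M.-C. Lee and F. Schulze. Uniqueness of Ricci flows from singular initial data. arXiv:2611.06814.

\bibitem[Ham93]{Ham93} R. Hamilton. Monotonicity formulas for parabolic flows on manifolds. \emph{Comm. Anal. Geom.} 1, 1993.

\bibitem[Ham95]{Ham95} R. Hamilton. A compactness property for solutions of the Ricci flow. \emph{Amer. J. Math.} 117, 1995.

\bibitem[Hui90]{Hui90} G. Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.} 31, 1990.

\bibitem[JXY13]{JXY13} J. Jost, Y. L. Xin and L. Yang. The Gauss image of entire graphs of higher codimension and Bernstein type theorems. \emph{Calc. Var. Partial Differential Equations} 47, 2013.

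\bibitem[Kar77]{Kar77} H. Karcher. Riemannian center of mass and mollifier smoothing. \emph{Comm. Pure Appl. Math.} 30, 1977.

\bibitem[Ket15]{Ket15} C. Ketterer. Cones over metric measure spaces and the maximal diameter theorem. \emph{J. Math. Pures Appl.} 103, 2015.

\bibitem[Lai19]{Lai19} Y. Lai. Ricci flow under local almost non-negative curvature conditions. \emph{Adv. Math.} 343, 2019.

\bibitem[LS23]{LS23} A. Lytchak and S. Stadler. Ricci curvature in dimension 2. \emph{J. Eur. Math. Soc.} 25, 2023.

\bibitem[LT22]{LT22} M.-C. Lee and L.-F. Tam. Rigidity of Lipschitz map using harmonic map heat flow. arXiv:2207.11017.

\bibitem[LTW23]{LTW23} M.-C. Lee, L.-F. Tam and J. Wan. Rigidity of area non-increasing maps. arXiv:2312.10940.

\bibitem[MZ55]{MZ55} D. Montgomery and L. Zippin. \emph{Topological transformation groups}. Interscience, 1955.

\bibitem[Shi89]{Shi89} W.-X. Shi. Deforming the metric on complete Riemannian manifolds. \emph{J. Differential Geom.} 30, 1989.

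\bibitem[Shi97]{Shi97} W.-X. Shi. Ricci flow and the uniformization on complete noncompact K\"ahler manifolds. \emph{J. Differential Geom.} 45, 1997.

\bibitem[SS13]{SS13} F. Schulze and M. Simon. Expanding solitons with non-negative curvature operator coming out of cones. \emph{Math. Z.} 275, 2013.

\bibitem[ST21]{ST21} M. Simon and P. Topping. Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces. \emph{Geom. Topol.} 25, 2021.

\bibitem[ST22]{ST22} M. Simon and P. Topping. Local control on the geometry in 3D Ricci flow. \emph{J. Differential Geom.} 122, 2022.

\bibitem[TW04]{TW04} M.-P. Tsui and M.-T. Wang. Mean curvature flows and isotopy of maps between spheres. \emph{Comm. Pure Appl. Math.} 57, 2004.

\bibitem[Wan02]{Wan02} M.-T. Wang. Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension. \emph{Invent. Math.} 148, 2002.

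\end{thebibliography}
\end{document}
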